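# A proof of Mader's conjecture on subdivisions in digraphs of large out-degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1985 Mader conjectured that every digraph of sufficiently large minimum out-degree contains a subdivision of the transitive tournament on $k$ vertices. The conjecture was open for every $k\ge5$. We prove it, showing that minimum out-degree $2\cdot10^5k^5$ suffices. For acyclic digraphs whose directed paths have bounded length, we obtain a bound linear in the number of vertices and arcs. We also prove that every regular digraph of degree at least $Ck^2$ contains a subdivision of the complete digraph on $k$ vertices, which is optimal up to the constant $C$.

## 1. Introduction

Digraphs are finite and nonempty and have no loops or parallel arcs. Opposite arcs are allowed. Paths and walks in digraphs are directed. A *subdivision* of $H$ is obtained by replacing its arcs with internally vertex-disjoint paths.

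Let $\operatorname{mader}(H)$ be the least $d$ such that every digraph $D$ with minimum out-degree $\delta^+(D)\ge d$ contains a subdivision of $H$, and let it be $\infty$ if there is no such $d$. We write $v(H)$ for the number of vertices of $H$, and $s(H)$ for the number of vertices plus the number of arcs. The transitive tournament on $k$ vertices is denoted by $TT_k$.

Bollobás and Thomason [3] and Komlós and Szemerédi [8] proved that average degree $Ck^2$ forces a subdivision of $K_k$ in an undirected graph. The direct analogue for digraphs is false. A construction of Thomassen [18] shows that $\operatorname{mader}(H)=\infty$ for the complete digraph on three vertices. Mader proposed the following replacement.

**Conjecture (Mader [13], 1985).** For every acyclic digraph $H$, the number $\operatorname{mader}(H)$ is finite. Equivalently, $\operatorname{mader}(TT_k)$ is finite for every $k$.

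### Previous results

- Mader proved that $\operatorname{mader}(TT_4)=3$ [15]. He also proved the conjecture when $H$ consists of paths of length two with common ends [14].
- Aboulker, Cohen, Havet, Lochet, Moura and Thomassé [1] proved it for oriented paths, in-arborescences and oriented cycles with two blocks. They posed the case of oriented trees as a separate conjecture.
- Gishboliner, Steiner and Szabó [7] proved it for all oriented cycles.
- Lochet [11] proved the weaker statement with immersions in place of subdivisions.
- It was known for dense host digraphs (Kühn, Osthus and Young [9]) and for tournament hosts (Girão, Popielarz and Snyder [6]).
- For regular hosts of large degree, Steiner [17] found subdivisions of cylindrical walls, which are planar and subcubic. He also found linearly many cycles that meet only in one common vertex.

Picasarri-Arrieta and Rambaud [16] studied the problem under an additional digirth condition. Chen, Hou, Hou, Liu, Wang and Zhou [5] determined the exact digirth at which out-degree two forces a subdivision of the cycle with two blocks of length $k$. They asked for the value of $\operatorname{mader}(\Theta)$ when $\Theta$ consists of three or more internally disjoint paths of prescribed lengths with common ends. Even its finiteness was unknown in general; see [1].

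### New results

**Theorem 1.** Every acyclic digraph $H$ satisfies
$$\operatorname{mader}(H)\le 2\cdot10^5\,v(H)^3s(H).$$
In particular, $\operatorname{mader}(TT_k)\le2\cdot10^5k^5$, and Mader's conjecture is true.

This also proves the oriented tree conjecture of [1], with the bound $O(n^4)$ for trees on $n$ vertices. The same bound holds for the digraphs $\Theta$ on $n$ vertices.

**Theorem 2.** If $H$ is acyclic and every path in $H$ has at most $\ell$ vertices, then
$$\operatorname{mader}(H)\le2^{50\ell}s(H).$$

Complete digraphs show that $\operatorname{mader}(H)\ge v(H)-1$. So for fixed $\ell$, Theorem 2 determines $\operatorname{mader}(H)$ up to a constant factor whenever $s(H)=O(v(H))$. This covers oriented trees and the digraphs $\Theta$. For example, out-degree $O(t)$ forces two vertices joined by $t$ internally disjoint paths.

Theorem 2 also implies the theorem of [3, 8]. Subdivide each edge of $K_k$ once and orient all edges away from the new vertices to obtain $H$. Then apply Theorem 2 to a graph of large minimum degree, with each edge replaced by two opposite arcs.

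A digraph is *$d$-regular* if all its in-degrees and out-degrees equal $d$. For such hosts, $H$ need not be acyclic.

**Theorem 3.** There is an absolute constant $C$ such that, for every digraph $H$, every $d$-regular digraph with $d\ge Cs(H)$ contains a subdivision of $H$. In particular, $d\ge Ck^2$ forces a subdivision of the complete digraph on $k$ vertices.

The order $k^2$ is optimal, by a standard example. In a subdivision of $K_k$ inside $K_{d,d}$, at least $k^2/4-k/2$ pairs of branch vertices lie on a common side. Each such pair needs its own subdividing vertex, so $d>k^2/8$. This also gives $\operatorname{mader}(TT_k)>k^2/8$.

### The method

We look for pairs of vertices joined by a random path whose vector of visiting probabilities has small Euclidean norm. Independent paths of this kind rarely meet, however long they are.

To find such pairs, we construct random walks that are steered so that no single vertex is likely to be visited. We lengthen the walks until some vector of expected visit counts first exceeds a fixed small norm. This must happen because the digraph is finite. We then use that vector as a weight function to choose the branch vertices greedily.

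Measuring intersections by the squared norm of a Green function is classical [10], as is the connection between random paths and flows of small energy [12]. Broder, Frieze and Upfal [4] combined random walks with the local lemma to select paths in expanders. Our proofs of Theorems 1 and 2 use no outside result except the local lemma.

**Notation.** The host digraph is $D$, with vertex set $V$. On $\mathbb R^V$ we use the standard inner product, the Euclidean norm $\|\cdot\|$ and the standard basis $(e_v)$. For $f\in\mathbb R^V$ and $Y\subseteq V$, the vector $f|_Y$ agrees with $f$ on $Y$ and is zero elsewhere. The set of internal vertices of a path $Q$ is $\operatorname{int}Q$.

## 2. Linking by random paths

We use the Lovász local lemma in the following form [2, Chapter 5]. Suppose that each event $E$ in a finite family is mutually independent of the other events outside a set $\Gamma(E)$. Suppose also that there are numbers $x_E\in[0,1)$ with
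$$\Pr(E)\le x_E\prod_{E'\in\Gamma(E)}(1-x_{E'}).$$
Then with positive probability none of the events occurs.

**Lemma 4.** Let $H$ be a digraph with $V(H)\subseteq V$. For each arc $e=ab$ of $H$, let $Q_e$ be a random $(a,b)$-path in $D$, and suppose these paths are independent. If, for every $e$,
$$\Pr(\operatorname{int}Q_e\cap V(H)\ne\emptyset)+\sum_{f\ne e}\Pr(\operatorname{int}Q_e\cap\operatorname{int}Q_f\ne\emptyset)\le\frac18, \tag{1}$$
then $D$ contains a subdivision of $H$.

*Proof.* Consider all the events appearing in (1). Let $\Gamma(E)$ consist of the other events that involve a path involved in $E$. Each event involves at most two paths, so the probabilities in $\Gamma(E)$ sum to at most $1/4$. With $x_E=2\Pr(E)$ we get
$$\prod_{E'\in\Gamma(E)}(1-x_{E'})\ge1-\sum_{E'\in\Gamma(E)}x_{E'}\ge\frac12 .$$
By the local lemma, some choice of the paths avoids all the events. These paths form a subdivision of $H$. ∎

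**Definition.** An ordered pair $(a,b)$ of distinct vertices is *$\rho$-thick* if there is a random $(a,b)$-path $Q$ in $D$ such that
$$\sum_{w\in V}\Pr(w\in\operatorname{int}Q)^2\le\rho .$$

**Lemma 5.** Let $H$ be a digraph with $V(H)\subseteq V$, and let $\rho\le1/(100s(H))$. If $(a,b)$ is $\rho$-thick for every arc $ab$ of $H$, then $D$ contains a subdivision of $H$.

*Proof.* Choose the paths $Q_e$ independently from distributions that witness thickness, and put $q_e(w)=\Pr(w\in\operatorname{int}Q_e)$. By the union bound and Cauchy–Schwarz, the left side of (1) is at most
$$\sum_{w\in V(H)}q_e(w)+\sum_{f\ne e}\langle q_e,q_f\rangle\le\sqrt{v(H)\rho}+s(H)\rho\le\frac1{10}+\frac1{100}<\frac18 .$$
Apply Lemma 4. ∎

## 3. A steered random walk

Throughout this section, fix $\lambda,\rho\in(0,1]$ and assume that
$$\delta^+(D)\ge d:=\frac{64}{\lambda^3\rho}. \tag{2}$$
Define $r,\varepsilon>0$ by
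$$r^2=\frac{\lambda\rho}2,\qquad \varepsilon=\lambda r^2 .$$
Then $d=32r^2/\varepsilon^2$ and $d\varepsilon=32/\lambda\ge4$.

**Lemma 6.** There are an integer $T\ge1$, nonempty sets $S_{v,t}\subseteq N^+(v)$ for $v\in V$ and $1\le t\le T$, and nonnegative vectors $g_{v,t}\in\mathbb R^V$ given by
$$g_{v,0}=0,\qquad g_{v,t}=\frac1{|S_{v,t}|}\sum_{y\in S_{v,t}}\bigl(e_y+g_{y,t-1}\bigr), \tag{3}$$
such that:

- **(a)** every entry of $g_{v,t}$ is at most $\varepsilon$, for all $v$ and all $t\le T$;
- **(b)** $\|g_{v,t}\|\le r$ for all $v$ and all $t<T$;
- **(c)** $\|g_{x,T}\|>r$ for some $x\in V$.

*Proof.* Suppose that all the vectors $g_{y,t-1}$ have been defined, with entries at most $\varepsilon$ and norms at most $r$. This holds for $t=1$. Fix $v$, and put
$$f=\frac1{|N^+(v)|}\sum_{y\in N^+(v)}g_{y,t-1},\qquad S_{v,t}=\{z\in N^+(v):f(z)\le\varepsilon/4\}.$$
Since $\|f\|\le r$, at most $16r^2/\varepsilon^2=d/2$ entries of $f$ exceed $\varepsilon/4$. Hence $|S_{v,t}|\ge|N^+(v)|/2\ge d/2$.

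Define $g_{v,t}$ by (3). If $z\in S_{v,t}$, then
$$g_{v,t}(z)\le \frac2d+2f(z)\le\varepsilon .$$
If $z\notin S_{v,t}$, then $g_{v,t}(z)$ is an average of numbers $g_{y,t-1}(z)\le\varepsilon$. So (a) holds at time $t$.

If some $g_{v,t}$ has norm greater than $r$, stop and put $T=t$. Otherwise continue. By (3), the entries of $g_{v,t}$ sum to $t$, so $\|g_{v,t}\|\ge t/\sqrt{|V|}$. The process therefore stops. ∎

For $a\in V$ and $t\le T$, define the *$(a,t)$-walk* $X_0,\dots,X_t$ as follows. Put $X_0=a$, and for $0\le i<t$ choose $X_{i+1}$ uniformly from $S_{X_i,\,t-i}$. By (3) and induction on $t$,
$$g_{a,t}(b)=\sum_{j=1}^t\Pr(X_j=b). \tag{4}$$
Conditional on $X_i=w$, the walk $X_i,\dots,X_t$ is distributed as the $(w,t-i)$-walk.

For $a\in V$, let
$$F(a)=\{a\}\cup\{b\ne a:(a,b)\text{ is not }\rho\text{-thick}\}.$$
The next lemma is the main estimate.

**Lemma 7.** For all $a\in V$ and $t<T$, we have $\bigl\|g_{a,t}|_{F(a)}\bigr\|^2\le\lambda r^2$.

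*Proof.* Write $g=g_{a,t}$, and let $X_0,\dots,X_t$ be the $(a,t)$-walk. Define
$$J(w,b)=\sum_{1\le i<j\le t}\Pr(X_i=w,\ X_j=b)=\sum_{i=1}^t\Pr(X_i=w)\,g_{w,t-i}(b).$$
The triangle inequality, Lemma 6(b) and (4) give $\|J(w,\cdot)\|\le r\,g(w)$. Therefore
$$\sum_{w,b}J(w,b)^2\le r^2\|g\|^2\le r^4. \tag{5}$$

Fix $b\ne a$ with $g(b)>0$. Consider the pairs $(\omega,j)$ in which $\omega$ is a trajectory of the walk, $1\le j\le t$, and $\omega$ is at $b$ at time $j$. Choose such a pair with probability $\Pr(\omega)/g(b)$. By (4), these probabilities sum to one.

Erase cycles from the first $j$ steps of $\omega$ to obtain an $(a,b)$-path $Q$. Every internal vertex of $Q$ is visited by $\omega$ at some time $i$ with $1\le i<j$. Hence
$$\Pr(w\in\operatorname{int}Q)\le\frac{J(w,b)}{g(b)}\qquad\text{for every }w.$$
If $(a,b)$ is not $\rho$-thick, it follows that
$$\rho\,g(b)^2\le\sum_wJ(w,b)^2 .$$
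This inequality also holds when $g(b)=0$. Sum it over $b\in F(a)\setminus\{a\}$, and use (5) and $g(a)\le\varepsilon$. We obtain
$$\bigl\|g|_{F(a)}\bigr\|^2\le\frac{r^4}\rho+\varepsilon^2=\frac{\lambda r^2}2+\lambda^2r^4\le\lambda r^2,$$
since $\lambda r^2\le1/2$. ∎

Fix $x$ as in Lemma 6(c), and put
$$u=g_{x,T},\qquad R=\|u\|>r .$$
For $Y\subseteq V$, define
$$c(Y)=\max\bigl\{\langle g_{v,t},u|_Y\rangle:v\in V,\ 0\le t\le T\bigr\}.$$
Taking $(v,t)=(x,T)$ gives
$$c(Y)\ge\bigl\|u|_Y\bigr\|^2. \tag{6}$$

The next lemma is a finite-time version of the maximum principle for Green functions. It says that $c(Y)$ is almost attained by a walk that starts in $Y$.

**Lemma 8.** If $c(Y)>0$, then there are $y\in Y$ and $t<T$ with $\langle g_{y,t},u|_Y\rangle\ge c(Y)-\varepsilon$.

*Proof.* Choose $(v,t')$ attaining $c(Y)$, with $t'$ as small as possible. Then $t'\ge1$. By (3), some $y\in S_{v,t'}$ satisfies
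$$u|_Y(y)+\langle g_{y,t'-1},u|_Y\rangle\ge c(Y).$$
By the minimality of $t'$, the second term is less than $c(Y)$. So $u|_Y(y)>0$, which forces $y\in Y$. Since $u(y)\le\varepsilon$ by Lemma 6(a), we may take $t=t'-1$. ∎

## 4. Proof of Theorem 1

Let $n=v(H)$, and put
$$\lambda=\frac1{3n},\qquad \rho=\frac1{100s(H)}.$$
Then $64/(\lambda^3\rho)=172800\,n^3s(H)$. So Section 3 applies to every $D$ with $\delta^+(D)\ge2\cdot10^5n^3s(H)$.

We construct vertices $y_1,\dots,y_n$ and sets $V=Y_0\supseteq Y_1\supseteq\dots\supseteq Y_n$ with $c(Y_i)>0$. By (6), $c(Y_0)\ge R^2$.

Suppose that $i\le n$ and that $Y_{i-1}$ has been defined, with $c(Y_{i-1})>0$. Lemma 8 gives $y_i\in Y_{i-1}$ and $t_i<T$ such that
$$\langle g_{y_i,t_i},u|_{Y_{i-1}}\rangle\ge c(Y_{i-1})-\varepsilon .$$
Put
$$Z_i=Y_{i-1}\cap F(y_i),\qquad Y_i=Y_{i-1}\setminus Z_i .$$
By Cauchy–Schwarz and Lemma 7,
$$c(Y_i)\ge\langle g_{y_i,t_i},u|_{Y_{i-1}}\rangle-\langle g_{y_i,t_i},u|_{Z_i}\rangle\ge c(Y_{i-1})-\varepsilon-\sqrt\lambda\,r\,\bigl\|u|_{Z_i}\bigr\| .$$

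The sets $Z_1,\dots,Z_i$ are disjoint, so $\sum_{j\le i}\|u|_{Z_j}\|\le\sqrt i\,R$. Summing the losses, and using $\varepsilon=\lambda r^2$ and $r<R$, we get
$$c(Y_i)\ge R^2\bigl(1-i\lambda-\sqrt{i\lambda}\bigr)\ge R^2\Bigl(1-\frac13-\frac1{\sqrt3}\Bigr)>0 .$$
Thus the construction runs for all $n$ steps.

If $i<j$, then $y_j\in Y_i$, so $y_j\notin F(y_i)$. Hence $y_1,\dots,y_n$ are distinct, and $(y_i,y_j)$ is $\rho$-thick whenever $i<j$.

Since $H$ is acyclic, we can identify its vertices with $y_1,\dots,y_n$ so that every arc goes from a smaller index to a larger one. Lemma 5 now gives a subdivision of $H$ in $D$. The bound for $TT_k$ follows from $s(TT_k)\le k^2$. ∎

## 5. Proof of Theorem 2

Put
$$\lambda=48^{-2\ell},\qquad\rho=\frac1{300s(H)} .$$
Since $19200<2^{15}$ and $48^6<2^{34}$, we have
$$\frac{64}{\lambda^3\rho}=19200\cdot48^{6\ell}s(H)\le2^{50\ell}s(H).$$
So Section 3 applies to every $D$ with $\delta^+(D)\ge2^{50\ell}s(H)$.

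Define a probability measure on $V$ by $\pi(Y)=\|u|_Y\|^2/R^2$. Each vertex has measure at most $\varepsilon^2/r^2=\lambda^2r^2\le\lambda\rho$. Consequently,
$$\pi(Y)\ge\lambda\quad\Longrightarrow\quad|Y|\ge1/\rho\ge s(H). \tag{7}$$
Let $L(\tau)=\{a\in V:\pi(F(a))\le12\tau\}$.

**Lemma 9.** If $\lambda\le\tau\le1/2$, then $\pi(L(\tau))\ge\tau$.

*Proof.* Suppose not, and put $Y=V\setminus L(\tau)$. By (6), $c(Y)\ge(1-\tau)R^2$. Lemma 8 gives $a\in Y$ and $t<T$ with
$$\langle g_{a,t},u\rangle\ge\langle g_{a,t},u|_Y\rangle\ge(1-\tau-\lambda)R^2 .$$
Put $p=\pi(F(a))$, and split the inner product over $F(a)$ and its complement. Lemmas 7 and 6(b) give
$$\frac{\langle g_{a,t},u\rangle}{R^2}\le\sqrt{\lambda p}+\sqrt{1-p}\le\Bigl(\lambda+\frac p4\Bigr)+\Bigl(1-\frac p2\Bigr).$$
Hence $p\le4\tau+8\lambda\le12\tau$, which contradicts $a\notin L(\tau)$. ∎

For $0\le i\le2\ell-1$, put $\tau_i=48^i\lambda$, so that $\lambda\le\tau_i\le1/48$. For $1\le j\le\ell$, define
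$$M_j=L(\tau_{2j-2}),\qquad B_j=\Bigl\{b\in L(\tau_{2j-1}):\ \pi\{w\in M_j:b\in F(w)\}\le\tfrac12\pi(M_j)\Bigr\}.$$
Double counting gives
$$\sum_{b\in V}\pi(b)\,\pi\{w\in M_j:b\in F(w)\}=\sum_{w\in M_j}\pi(w)\,\pi(F(w))\le12\tau_{2j-2}\,\pi(M_j).$$
By Markov's inequality and Lemma 9,
$$\pi(B_j)\ge\tau_{2j-1}-24\tau_{2j-2}=\tfrac12\tau_{2j-1}\ge\lambda. \tag{8}$$

Now let $i<j$, $a\in B_i$ and $b\in B_j$. Then $\pi(F(a))\le12\tau_{2j-3}=\tau_{2j-2}/4$. So the set of $w\in M_j$ for which both $(a,w)$ and $(w,b)$ are $\rho$-thick has measure at least
$$\tfrac12\pi(M_j)-\pi(F(a))\ge\tfrac14\tau_{2j-2}\ge\lambda. \tag{9}$$

Define the *level* of a vertex of $H$ to be the largest number of vertices on a path of $H$ ending there. Levels lie in $\{1,\dots,\ell\}$ and increase strictly along arcs.

By (7) and (8), we can place the vertices of $H$ at distinct vertices of $D$, with those of level $j$ in $B_j$. By (7) and (9), we can then choose for each arc $ab$ of $H$ a previously unused vertex $w_{ab}$ such that $(a,w_{ab})$ and $(w_{ab},b)$ are $\rho$-thick. These choices are possible because only $s(H)$ vertices are used in total.

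Let $H'$ be obtained from $H$ by subdividing each arc $ab$ with $w_{ab}$. Then $s(H')\le3s(H)$, so Lemma 5 gives a subdivision of $H'$ in $D$. This is also a subdivision of $H$. ∎

## 6. Proof of Theorem 3

Let $D$ be $d$-regular. All constants implicit in $O(\cdot)$ and $\Omega(\cdot)$ below are absolute.

We find sets $A,Y,B$ with suitable random walks from every vertex of $A$ to every vertex of $Y$, and from every vertex of $Y$ to every vertex of $B$. We then find many disjoint paths from $B$ back to $A$. For this last step we use the balance of cuts in a regular digraph, as Steiner does in [17].

We need two further standard results.

**Menger's theorem.** The maximum number of vertex-disjoint paths from a set $B$ to a set $A$ equals the minimum size of a vertex set that meets all such paths. Paths of length zero are allowed.

**Szemerédi's regularity lemma** (see [19, Section 2.1]). A pair $(U,U')$ of vertex sets in a graph is *$\beta$-regular* if, for all $X\subseteq U$ and $X'\subseteq U'$ with $|X|\ge\beta|U|$ and $|X'|\ge\beta|U'|$, the edge densities of $(X,X')$ and $(U,U')$ differ by at most $\beta$. For each $\beta>0$ there is an $M$ with the following property. Every partition of an $n$-vertex graph into seven parts has a refinement into at most $M$ parts such that the sum of $|U||U'|$ over the pairs that are not $\beta$-regular is at most $\beta n^2$.

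### Step 1: choosing a time scale

Let $P$ be the transition matrix of the simple random walk on $D$. It is doubly stochastic. Let $\mu(t)$ be the largest entry of $P^t$. Then $\mu$ is nonincreasing, $\mu(1)=1/d$, and $\mu(t)\ge1/|V|$.

Hence there is a least $j\ge0$ with $\mu(16^{j+1})\ge16^{-3}\mu(16^j)$. Put $T=16^j$ and $N=1/\mu(T)$. By minimality, $\mu(16^i)\le16^{-3i}/d$ for $0\le i\le j$. It follows that
$$N\ge dT^3,\qquad \sum_{t=1}^T\sqrt{\mu(t)}\le\sum_{i\ge0}\frac{15\cdot16^i\cdot 64^{-i}}{\sqrt d}=\frac{20}{\sqrt d}. \tag{10}$$

Let $K=P^{2T}$. Its entries are at most $1/N$, and there are vertices $x,z$ with $K^8(x,z)\ge2^{-12}/N$.

Put $\gamma=2^{-17}$. Call an ordered pair $(a,b)$ *heavy* if $K(a,b)\ge\gamma/N$; here $a=b$ is allowed. For $1\le i\le7$, let
$$W_i=\{v:K^i(x,v)\ge\gamma/N\},$$
so that $|W_i|\le N/\gamma$. Expand
$$K^8(x,z)=\sum_{v_1,\dots,v_7}K(x,v_1)K(v_1,v_2)\cdots K(v_7,z).$$
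All powers of $K$ are doubly stochastic. So for each $i\le7$, the terms with $v_i\notin W_i$ contribute at most $\gamma/N$. For the same reason, for each $i\le6$, the terms in which $(v_i,v_{i+1})$ is not heavy contribute at most $\gamma/N$.

The remaining terms sum to at least $(2^{-12}-13\gamma)/N\ge2^{-13}/N$, and each is at most $N^{-8}$. Thus at least $2^{-13}N^7$ sequences in $W_1\times\dots\times W_7$ have all their consecutive pairs heavy. Call these sequences *chains*.

### Step 2: the sets $A$, $Y$ and $B$

Form a graph on disjoint copies of $W_1,\dots,W_7$ by joining $v\in W_i$ to $w\in W_{i+1}$ when $(v,w)$ is heavy. Its order $n$ satisfies $n\le7N/\gamma$ and $n^7\ge2^{-13}N^7$.

Apply the regularity lemma with an absolute constant $\beta<1/4$ so small that $4\beta(7/\gamma)^7<2^{-13}$. Delete the edges in pairs that are not $\beta$-regular, the edges in pairs of density below $2\beta$, and the edges meeting parts of size below $\beta n/M$. This deletes at most $4\beta n^2$ edges, and each edge lies in at most $n^5$ chains. So some chain survives.

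We obtain parts $U_i\subseteq W_i$ of size $\Omega(N)$ such that each pair $(U_i,U_{i+1})$ is $\beta$-regular with density at least $2\beta$. Say that a vertex is *typical for* $U_i$ if it has at least $\beta|U_i|$ neighbours there. Define:

- $A$ as the set of vertices of $U_1$ that are typical for $U_2$;
- $Y$ as the set of vertices of $U_4$ that are typical for both $U_3$ and $U_5$;
- $B$ as the set of vertices of $U_7$ that are typical for $U_6$.

By regularity, each of these sets contains at least a $1-2\beta$ fraction of its part, and so has size $\Omega(N)$. We now regard them as subsets of $V$; they may overlap.

For $a\in A$ and $y\in Y$, regularity gives at least $\beta^3|U_2||U_3|$ edges between the neighbours of $a$ in $U_2$ and the neighbours of $y$ in $U_3$. The same argument applies to $Y$ and $B$. Hence:

**(∗)** For every $(v,v')\in(A\times Y)\cup(Y\times B)$, there are $\Omega(N^2)$ pairs $(w,w')$ such that $(v,w)$, $(w,w')$ and $(w',v')$ are all heavy.

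### Step 3: short connecting walks

The *load* of a random walk is the vector whose $w$-entry is the expected number of its visits to $w$, not counting its first and last positions.

Let $(a,b)$ be heavy. Take the simple random walk of length $2T$ from $a$, conditioned to end at $b$. Its load at $w$ is
$$\sum_{t=1}^{2T-1}\frac{P^t(a,w)P^{2T-t}(w,b)}{K(a,b)}\le\frac1\gamma\sum_{t=1}^T\bigl(P^t(a,w)+P^t(w,b)\bigr),$$
because one of the two exponents in each product is at least $T$. Every row and every column of $P^t$ has squared norm at most $\mu(t)$. By (10), the load therefore has norm $O(d^{-1/2})$.

For $(v,v')$ as in (∗), choose one of the pairs $(w,w')$ uniformly at random, and concatenate the three conditioned walks. Each vertex lies in at most $2N/\gamma$ heavy pairs. So the distributions of $w$ and $w'$ have entries $O(1/N)$, and hence norms $O(N^{-1/2})=O(d^{-1/2})$.

We have obtained a random walk from $v$ to $v'$ of length $6T$ whose load has norm $O(d^{-1/2})$. Call it a *connector*.

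### Step 4: return paths

Let $S\subseteq V$ meet every path from $B$ to $A$. Let $X$ be the set of vertices reachable from $B\setminus S$ in $D-S$. Then $A\cap X=\emptyset$ and $B\subseteq X\cup S$.

Every arc leaving $X$ ends in $S$, so there are at most $d|S|$ such arcs. Since $D$ is regular, the same number of arcs enter $X$.

Place unit mass on each vertex of $A$, and let the mass move according to $P$ for $12T$ steps. Since $P$ is doubly stochastic, no vertex ever holds more than unit mass. So each arc carries at most $1/d$ in each step. The final mass in $X\cup S$ is therefore at most $12T|S|+|S|$.

On the other hand, (∗) gives $K^3(v,v')=\Omega(1/N)$ for all $(v,v')\in(A\times Y)\cup(Y\times B)$. So the final mass in $B$ is at least
$$\sum_{a\in A}\sum_{y\in Y}\sum_{b\in B}K^3(a,y)K^3(y,b)=\Omega(N).$$
Thus $|S|=\Omega(N/T)$. By Menger's theorem and (10), there is a family $\mathcal R$ of $\Omega(dT^2)$ vertex-disjoint paths from $B$ to $A$.

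### Step 5: linking

Suppose that $d\ge Cs(H)$, where $C$ is a sufficiently large absolute constant. Since $|Y|=\Omega(d)$, we may identify $V(H)$ with a subset of $Y$.

Independently for each arc $e=yy'$ of $H$, choose $R_e\in\mathcal R$ uniformly at random. Then choose a connector from $y$ to the first vertex of $R_e$, and a connector from the last vertex of $R_e$ to $y'$. Let $I_e$ be the set of vertices at internal positions of these two connectors.

The concatenated walk contains a $(y,y')$-path $Q_e$ with $\operatorname{int}Q_e\subseteq I_e\cup V(R_e)$. We have $|I_e|\le12T$. By Step 3 and the triangle inequality, the vector $(\Pr(w\in I_e))_{w\in V}$ has norm $O(d^{-1/2})$.

For $e\ne f$, independence and the disjointness of the paths in $\mathcal R$ give
$$\Pr(I_e\cap I_f\ne\emptyset)=O(1/d),$$
$$\Pr(I_e\cap V(R_f)\ne\emptyset)\le\frac{12T}{|\mathcal R|}=O(1/d),$$
$$\Pr(V(R_e)\cap V(R_f)\ne\emptyset)=\frac1{|\mathcal R|}=O(1/d).$$
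Similarly,
$$\Pr(\operatorname{int}Q_e\cap V(H)\ne\emptyset)\le O\bigl(\sqrt{v(H)/d}\bigr)+\frac{v(H)}{|\mathcal R|}.$$
The left side of (1) is therefore $O\bigl(\sqrt{s(H)/d}+s(H)/d\bigr)$, which is at most $1/8$ when $C$ is large enough. Lemma 4 gives a subdivision of $H$.

The last assertion of the theorem follows because the complete digraph on $k$ vertices has $s(H)=k^2$. ∎

## 7. A remaining question

We have shown that
$$k^2/8<\operatorname{mader}(TT_k)\le2\cdot10^5k^5 .$$
We do not determine the correct exponent. Theorem 3 gives order $k^2$ for regular hosts, and it is natural to ask whether $\operatorname{mader}(TT_k)=O(k^2)$ in general.

## References

1. P. Aboulker, N. Cohen, F. Havet, W. Lochet, P. F. S. Moura and S. Thomassé, Subdivisions in digraphs of large out-degree or large dichromatic number, *Electron. J. Combin.* 26(3) (2019), P3.19.
2. N. Alon and J. H. Spencer, *The Probabilistic Method*, 4th ed., Wiley, 2016.
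3. B. Bollobás and A. Thomason, Proof of a conjecture of Mader, Erdős and Hajnal on topological complete subgraphs, *European J. Combin.* 19 (1998), 883–887.
4. A. Z. Broder, A. M. Frieze and E. Upfal, Static and dynamic path selection on expander graphs: a random walk approach, *Random Structures Algorithms* 14 (1999).
5. B. Chen, J. Hou, X. Hou, S. Liu, X. Wang and X. Zhou, The exact digirth and out-degree bounds for $C(k,k)$-subdivision and out-forest in digraphs, arXiv:2610.38574.
6. A. Girão, K. Popielarz and R. Snyder, Subdivisions of digraphs in tournaments, *J. Combin. Theory Ser. B* 146 (2021).
7. L. Gishboliner, R. Steiner and T. Szabó, Oriented cycles in digraphs of large outdegree, *Combinatorica* 42 (2022); arXiv:2008.13224.
8. J. Komlós and E. Szemerédi, Topological cliques in graphs II, *Combin. Probab. Comput.* 5 (1996).
9. D. Kühn, D. Osthus and A. Young, A note on complete subdivisions in digraphs of large outdegree, *J. Graph Theory* 57 (2008); arXiv:math/0605178.
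10. G. F. Lawler, *Intersections of Random Walks*, Birkhäuser, 1991.
11. W. Lochet, Immersion of transitive tournaments in digraphs with large minimum outdegree, *J. Combin. Theory Ser. B* 134 (2019).
12. R. Lyons and Y. Peres, *Probability on Trees and Networks*, Cambridge University Press, 2016.
13. W. Mader, Degree and local connectivity in digraphs, *Combinatorica* 5 (1985), 161–165.
14. W. Mader, Existence of vertices of local connectivity $k$ in digraphs of large outdegree, *Combinatorica* 15 (1995), 533–539.
15. W. Mader, On topological tournaments of order 4 in digraphs of outdegree 3, *J. Graph Theory* 21 (1996), 371–376.
16. L. Picasarri-Arrieta and C. Rambaud, Subdivisions in dicritical digraphs with large order or digirth, *European J. Combin.* (2024).
17. R. Steiner, Openly disjoint cycles and directed tree-width of regular digraphs, arXiv:2604.13700.
18. C. Thomassen, Even cycles in directed graphs, *European J. Combin.* 6 (1985), 85–89.
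19. Y. Zhao, *Graph Theory and Additive Combinatorics*, Cambridge University Press, 2023.
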